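\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newenvironment{proof}{\noindent{\em Proof. }}{\hfill$\Box$\medskip}
\newtheorem{nummer}{}[section]
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}[1]{(\ref{#1})}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{On linear groups generated by elements\\ with a commutator space of bounded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Fix an integer $k$. Without using the classification of finite simple groups, we determine the finite irreducible groups of large dimension, and the locally finite primitive groups of infinite dimension, that are generated by elements $d$ with $\dim[V,d]\le k$. The field and the orders of the generators are arbitrary. It follows that Hall's theorem on locally finite simple finitary groups is independent of the classification.\\

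\noindent
MSC 2020: 20H20, 20G40, 20E32, 20F50\\
Keywords: Linear groups, finitary groups, commutator spaces
\end{abstract}

\section{Introduction}

Extending work of Chermak on quadratic pairs, Cuypers \cite{cuypers} determines the linear groups over $\F_2$ generated by a class of elements $d$ of order $3$ for which $[V,d]=V(d-1)$ has dimension $2$. His arguments are elementary and allow $V$ to be infinite dimensional. Two small groups apart, every group he finds is classical or alternating. Similar theorems exist for transvections and long root elements \cite{ch,kantor,mcl} and for complex groups with $\dim[V,d]=2$ \cite{huffman}. Each depends on detailed knowledge of one kind of generator.

The principle behind these results is that a primitive group should be classical or alternating once $\dim V$ is large compared with $\dim[V,d]$. For permutation groups the corresponding statement goes back to Jordan. For linear groups it has, to our knowledge, been available only through the classification of finite simple groups (CFSG): see Hall, Liebeck and Seitz \cite{hls} and Guralnick and Saxl \cite{gs} for finite groups, and Hall \cite{hall} for infinite ones. Larsen and Pink \cite{lp} removed the CFSG from the structure theory of finite linear groups of bounded dimension. We do the same in unbounded dimension, for generators with a bounded commutator space. The groups named below are described in Section 2.

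\begin{nummer}{\bf Theorem.}\label{finite}
For each $k$ there is an $N(k)$ with the following property. Let $V$ have finite dimension $n\ge N(k)$ over an algebraically closed field $F$. Let $G\le\GL(V)$ be finite, irreducible and generated by elements $d$ with $\dim[V,d]\le k$. Then one of the following holds.
\begin{enumerate}
\item $V$ is a direct sum of $m$ subspaces of dimension at most $k$, on which $G$ induces $\Alt(m)$ or $\Sym(m)$.
\item $G$ is $\Alt(m)$ or $\Sym(m)$, and $V$ is the heart of the permutation module.
\item $F$ has characteristic $p>0$, and for some power $q$ of $p$ the group $G$ is conjugate to $\Sp_n(q)$ or to a group between $\SL_n(q)$ and $\GL_n(q)$, between $\SU_n(q)$ and ${\rm GU}_n(q)$, or between $\Omega^\epsilon_n(q)$ and ${\rm O}^\epsilon_n(q)$.
\end{enumerate}
\end{nummer}

\begin{nummer}{\bf Theorem.}\label{infinite}
Let $V$ have infinite dimension over an algebraically closed field $F$. Let $G\le\GL(V)$ be irreducible, primitive and generated by a normal set $D=D^{-1}$ of elements $d$ with $\dim[V,d]\le k$. Assume that $G$ is locally finite, or that $F$ has positive characteristic and all products of at most $2k^2+1$ elements of $D$ have finite order. Then one of the following holds.
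\begin{enumerate}
\item $G\simeq{\rm FAlt}(\Omega)$ or ${\rm FSym}(\Omega)$ for an infinite set $\Omega$.
\item $V=V_0\otimes_KF$ for a locally finite field $K$ and a $KG$-module $V_0$, and $G$ has a normal subgroup ${\rm T}(V_0,\Phi)$, ${\rm FSp}(V_0,f)$, ${\rm FSU}(V_0,f)$ or ${\rm F}\Omega(V_0,Q)$.
\end{enumerate}
\end{nummer}

\begin{nummer}{\bf Corollary.}\label{hallthm}
A locally finite simple group of finitary linear transformations is linear of finite degree, or is isomorphic to ${\rm FAlt}(\Omega)$ or to one of the four groups in Theorem \ref{infinite}(b).
\end{nummer}

The main point is that none of the proofs uses the CFSG. With the CFSG, Theorem \ref{finite} follows from \cite{gs}, even with $N(k)$ quadratic in $k$, and Corollary \ref{hallthm} is the main theorem of \cite{hall}. Our $N(k)$ is not explicit, and we say nothing about exceptions in small dimension.

The proof rests on a dichotomy. Over a finite field, an infinite dimensional $V$ lies in a compact space. If some nonzero orbit there has no limit other than $0$, then $G$ permutes this orbit finitarily. Otherwise repeated limits force orbits to grow faster than any polynomial. A rank argument then yields an element that moves the commutator space of a given subgroup without that subgroup detecting the move. Such an element produces root elements, and these identify $G$. The theorem of Larsen and Pink takes care of large fields.

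Several ingredients have a history. Gluing local actions by an ultraproduct goes back to Mal'cev and is central in \cite{hall}. The rank argument is an instance of the polynomial method of extremal combinatorics. Jezernik and Mi\v s\v ci\v c \cite{jm} use the same indicator polynomials, and Gram matrices of conjugates, to bound diameters of $\SL_n(q)$. Statement \R{lie} is a weak form of results in \cite{hls,gs}, which we reprove in order to keep track of what is assumed.

Section 2 contains the examples and the results we quote, and Section 3 the linear algebra. Classical groups are recognized in Section 4 and permutation groups in Section 5. Sections 6 and 7 prove the two theorems.

\section{The examples and their root elements}

Groups act on the right. The {\em degree} of $g\in\GL(V)$ is $\deg g=\dim[V,g]$, and $g$ is {\em finitary} if its degree is finite. In that case we put $\chi(g)=\tr(g-1)$. A commutator $[g,x]$ has degree at most $2\deg g$. For $\phi\in V^*$ and $u\in V$ we write $\phi\otimes u$ for the map $v\mapsto\phi(v)u$, and $g\phi$ for the functional $v\mapsto\phi(vg)$.

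The group ${\rm FSym}(\Omega)$ consists of the permutations of finite support, and ${\rm FAlt}(\Omega)$ of the even ones. For finite $\Omega$, the {\em heart} of $F\Omega$ is the space of vectors with coordinate sum $0$, modulo the constant vectors it contains. A permutation of degree at most $k$ on the heart moves at most $2k+4$ points.

If $\Phi\le V^*$ separates the vectors of $V$, then ${\rm T}(V,\Phi)$ is generated by the transvections $1+\phi\otimes u$ with $\phi\in\Phi$ and $\phi(u)=0$. For a nondegenerate alternating or Hermitian form $f$, the transvections preserving $f$ generate ${\rm FSp}(V,f)$ or ${\rm FSU}(V,f)$. For a quadratic form $Q$ with nondegenerate polar form, ${\rm F}\Omega(V,Q)$ is generated by the $(r,w)$-maps defined next.

Let $V$ be a $K$-space with a form $f$ satisfying $f(w,v)=\varepsilon f(v,w)^\sigma$. We take $f$ to be nondegenerate Hermitian, or nondegenerate alternating in odd characteristic, or the polar form of a quadratic form $Q$ which vanishes on no nonzero vector of $V^\perp$. A finite symplectic space of characteristic $2$ is the quotient of such a quadratic space by its $1$-dimensional radical, and the two spaces have the same isometry group.

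A vector $r\ne0$ is {\em singular} if $f(r,r)=0$, respectively $Q(r)=0$. For singular $r$ and $w\in r^\perp$, an {\em $(r,w)$-map} is an isometry $t$ with $rt=r$ and
$$vt\in v+f(v,r)w+Kr\qquad\mbox{for all }v\in V.$$
The product of an $(r,w)$-map and an $(r,w')$-map is an $(r,w+w')$-map. For a subspace $Z$ containing $r$, let $E(r,Z)$ be the group of all $(r,w)$-maps with $w\in Z\cap r^\perp$. It leaves $Z$ invariant. The following facts on these Eichler maps are standard, see \cite{taylor}.

\begin{nummer}\label{eichler}
Let $V$ be finite and of dimension at least $5$.
\begin{enumerate}
\item Suppose $f$ does not vanish on the subspace $M\le r^\perp$. A group containing some $(r,w)$-map for each $w\in M$ contains $E(r,M+Kr)$.
\item $E(r,Z)$ is transitive on the singular $1$-spaces of $Z$ outside $r^\perp$.
\item The groups $E(r,V)$ generate $\SU(V)$, $\Sp(V)$ or $\Omega(V)$, respectively.
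\end{enumerate}
\end{nummer}

For (a), note that an $(r,0)$-map is trivial in the orthogonal case. In the other cases it is a transvection, and commutators of the given maps provide all transvections with center $r$.

We quote five further results. None depends on the CFSG.

\begin{nummer}{\rm\bf (Jordan, Wielandt \cite[\S3.3]{dm})}\label{jordan}
A primitive group on $\Omega$ with a nontrivial element moving at most $c$ points contains ${\rm FAlt}(\Omega)$, provided $\Omega$ is infinite or large enough in terms of $c$.
\end{nummer}

\begin{nummer}{\rm\bf (McLaughlin \cite{mcl})}\label{mcl}
Let $V$ be a finite $K$-space. An irreducible group generated by full transvection groups $\{1+\lambda\phi\otimes u\mid\lambda\in K\}$ equals $\SL(V)$ or preserves a nondegenerate alternating form.
\end{nummer}

\begin{nummer}{\rm\bf (James \cite{james}, Wagner \cite{wagner})}\label{james}
For large $m$, the heart is the only nontrivial irreducible module of dimension less than $m^2/5$ for $\Alt(m)$ or its double cover, over any algebraically closed field.
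\end{nummer}

\begin{nummer}{\rm\bf (Steinberg \cite{steinberg}, L\"ubeck \cite{lubeck})}\label{steinberg}
With finitely many exceptions for the group, an irreducible projective representation of a finite simple group of Lie type in its own characteristic is the restriction of a rational representation of the corresponding simply connected algebraic group. If the rank $l$ is large, a nontrivial irreducible module of dimension less than $l^2/2$ is a Frobenius twist of the natural module or its dual. (For $B_l$ in characteristic $2$ the natural module has dimension $2l$.)
\end{nummer}

\begin{nummer}{\rm\bf (Larsen and Pink \cite{lp})}\label{lp}
A finite subgroup $\Gamma$ of $\GL_n$ in characteristic $p>0$ has normal subgroups $\Gamma_2\le\Gamma_1$ such that $|\Gamma:\Gamma_1|$ is bounded in terms of $n$, the group $\Gamma_2$ is solvable, and $\Gamma_1/\Gamma_2$ is a direct product of simple groups of Lie type in characteristic $p$.
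\end{nummer}

\section{Commutator spaces and charts}

In Sections 3, 4 and 5, $V$ is a space of dimension at least $2$ over a field $F$. The group $G\le\GL(V)$ is absolutely irreducible and generated by a normal set $D=D^{-1}$ of elements of degree at most $k$. By $D^j$ we denote the set of products of at most $j$ elements of $D$.

For $X\subseteq G$ put $U_X=[V,X]$, and let $W_X$ be the annihilator of $C_V(X)$ in $V^*$. If $X$ is finite, both spaces are finite dimensional, and $x-1\in W_X\otimes U_X$ for all $x\in\gen X$.

\begin{nummer}\label{length}
Let $M$ be an $FG$-module with $\dim[M,d]\le c$ for all $d\in D$. For $u\in M$, the set $uD^c$ spans the submodule generated by $u$.
\end{nummer}

\begin{proof}
Let $M_j$ be the span of $uD^j$. Suppose $ux\notin M_c$, where $x=d_0d_1\cdots d_c$ with all $d_j\in D$. As $D$ is normal, for each $0\le j\le c$ we can write $x=yd_0z$ with $y\in D^j$ and $z\in D^{c-j}$. Since $uyz\in M_c$, we get $uy(d_0-1)z\notin M_c$. So $uy(d_0-1)$ lies in $M_{j+1}$ but not in $M_j$. This gives $c+1$ independent vectors in $[M,d_0]$, a contradiction. Hence $M_{c+1}=M_c$.
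\end{proof}

\begin{nummer}\label{density}
For $d,e\in D$, the maps $(d-1)x(e-1)$ with $x\in D^{k^2}$ span $W_d\otimes U_e$.
\end{nummer}

\begin{proof}
By the density theorem, a basis $(u_1,\dots,u_a)$ of $U_d$ generates the module $V^a$. On this module $D$ has degree at most $k^2$. By \R{length}, every linear map $U_d\to V$ is induced by a linear combination of elements of $D^{k^2}$.
\end{proof}

Put $k_1=2k^2+1$.

\begin{nummer}\label{trace}
\begin{enumerate}
\item Let $V'$ be an absolutely irreducible $FG$-module on which $D$ has degree at most $k$. If the functions $\chi$ of $V$ and $V'$ agree on $D^{k_1}$, then $V\simeq V'$.
\item A perfect subfield of $F$ containing $\chi(D^{k_1})$ contains $\chi(G)$.
\item Let $K$ be a subfield containing $\chi(G)$, and let $X\subseteq G$ be finite. The $K$-linear combinations of the maps $g-1$, $g\in G$, that lie in $W_X\otimes U_X$ form a finite dimensional $K$-space.
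\end{enumerate}
\end{nummer}

\begin{proof}
Suppose $V\not\simeq V'$ and take $1\ne d\in D$. Argue as in \R{density} with bases of $[V,d]$ and $[V',d]$ together. We obtain a combination $\alpha$ of elements of $D^{2k^2}$ such that $(d-1)\alpha$ has trace $1$ on $V$ and vanishes on $V'$. This proves (a). For (b), extend scalars to $\bar F$ and apply (a) to the twists of $V$ by the automorphisms of $\bar F$ over the subfield. For (c), the functionals $a\mapsto\tr(ag)$, $g\in G$, separate the elements of $W_X\otimes U_X$, so finitely many of them do. On the space in question they take values in $K$.
\end{proof}

Let $X$ be a finite subset of $H\le G$, and let $U'\le U$ be $H$-invariant subspaces. The section $\bar U=U/U'$ {\em captures} $X$ if
$$U_X\le U,\qquad U_X\cap U'=0,\qquad U'\le C_V(X),\qquad U+C_V(X)=V.$$
Then $U_X$ embeds in $\bar U$ and $W_X$ in $\bar U^*$, and the images are the corresponding spaces for the action on $\bar U$. So the elements of $\gen X$ have the same degree and the same value of $\chi$ on $\bar U$ as on $V$. Also $\phi(uh)$ can be computed in $\bar U$ for $u\in U_X$, $\phi\in W_X$ and $h\in H$.

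A {\em chart} for $X$ is such a pair $(H,\bar U)$ in which $H$ is generated by finitely many elements of $D$ and $\bar U$ is absolutely irreducible. We write $\bar H$ for the group induced on $\bar U$.

\begin{nummer}\label{charts}
Every finite $X\subseteq D$ has a chart in which $\dim\bar U$ and the number of generators of $H$ are bounded in terms of $k$ and $|X|$.
\end{nummer}

\begin{proof}
We may assume $X$ contains a nontrivial element. As $C_V(G)=0$ and $[V,G]=V$, adding at most $2k|X|$ elements of $D$ gives a set $X_1$ with $U_X\cap C_V(X_1)=0$ and $U_{X_1}+C_V(X)=V$. By \R{density}, adding boundedly many more gives a group $H$ whose span contains $W_{X_1}\otimes U_{X_1}$. Let $U$ and $W$ be the $H$-modules generated by $U_{X_1}$ and $W_{X_1}$, and let $U'$ be the annihilator of $W$ in $U$. The span of $H$ contains $W\otimes U$, which induces all endomorphisms of $U/U'$. This section captures $X$, and $U\le U_H$.
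\end{proof}

\section{Invisible elements and classical groups}

An element $s\in G$ is {\em invisible} to $H\le G$ if $U_H(s-1)$ and $U_H(s^{-1}-1)$ are contained in $C_V(H)$. Let $\alpha\mapsto\alpha^*$ be the additive extension of inversion to $\Z G$.

\begin{nummer}\label{formula}
Let $s$ be invisible to $H$, and put $x=s-1$ and $y=s^{-1}-1$. For $h\in H$ and $\alpha$ in the augmentation ideal of $\Z H$, the group $G$ contains
$$t(\alpha,h)=1+(h^{-1}-1)\alpha x-y\alpha^*(h-1)-y\alpha^*(1-h^{-1})\alpha x.$$
\end{nummer}

\begin{proof}
For $a,b$ in the augmentation ideal, $axb$ and $ayb$ vanish on $V$. So does $axyb$, since $xy=-x-y$. Put $(a,b,c)=1+ax+yb+ycx$. It follows that
$$(a,b,c)(a',b',c')=(a+a',\,b+b',\,c+c'+ba'),\qquad (a,b,c)^h=(h^{-1}a,\,bh,\,c).$$
Moreover $h^{-1}h^s=(1-h^{-1},h-1,h-1)$. Multiplying such elements and their inverses, we find for each $\alpha$ an element $g=(\alpha,-\alpha^*,c)$ of $G$. Then $g^{-1}g^h=t(\alpha,h)$.
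\end{proof}

The next argument is modelled on Jordan's treatment of overlapping supports. The {\em rank} of a subspace is the rank of $f$ on it.

\begin{nummer}\label{grow}
Let $Y$ be a finite space with a form as in Section 2, on which $G$ acts by isometries with $Y/Y^\perp=V$. Let $r$ be singular and $M\le r^\perp$ a subspace of rank greater than $2k^2+2k$. Suppose $G$ contains an $(r,w)$-map for each $w\in M$. Then there is a $G$-invariant subspace $Z$ with $Z+Y^\perp=Y$ such that $E(v,Z)\le G$ for all singular $v\in Z$.
\end{nummer}

\begin{proof}
An isometry fixing a vector modulo $Y^\perp$ fixes that vector. So degrees on $Y$ and $V$ agree. Call $Z$ {\em full} if it has rank at least $2k+3$ and $E(v,Z)\le G$ for all singular $v\in Z\setminus Z^\perp$.

We claim that $Z$ of rank at least $2k+3$ is full as soon as $G$ contains $E(a,Z)$ and $E(b,Z)$ for singular $a,b\in Z$ with $f(a,b)\neq0$. Let $v\in Z\setminus Z^\perp$ be singular. If $v\perp a,b$, choose $w\in Z\cap\gen{a,b}^\perp$ with $f(v,w)\ne0$. An $(a,w)$-map adds a nonzero multiple of $a$ to $v$, and so moves $v$ outside $b^\perp$. By \R{eichler}(b), in all cases $\gen v$ is conjugate to $\gen a$ or $\gen b$ under $\gen{E(a,Z),E(b,Z)}$. This proves the claim.

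By \R{length} there is a $t\in D^k$ with $f(r,rt)\ne0$. The space $M_0=C_M(t)$ has rank greater than $2k$ and is perpendicular to $r$ and $rt$. By \R{eichler}(a), conjugation by $t$ and the claim, $\gen{r,rt}+M_0$ is full.

Now let $Z$ be a maximal full subspace and $d\in D$. Then $C_Z(d)$ has rank at least $3$, so it contains singular $a,b$ with $f(a,b)\neq0$. The group $G$ contains $E(a,Z)$ and its conjugate $E(a,Zd)$. As $b\in Z\cap Zd$, we have
$$(Z+Zd)\cap a^\perp=(Z\cap a^\perp)+(Zd\cap a^\perp).$$
So $E(a,Z+Zd)\le G$, and likewise for $b$. Thus $Z+Zd$ is full, and $Zd=Z$. Irreducibility of $V$ completes the proof.
\end{proof}

\begin{nummer}{\bf Theorem.}\label{recognition}
Let $G$ be finite and quasisimple, and let $F$ be finite. Let $(H,\bar U)$ be a chart for $X\subseteq D$ with $\dim\bar U>2k^2+2k$, and assume the following.
\begin{enumerate}
\item $\chi(\gen X)$ generates the field $F$.
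\item If $\sigma$ is an automorphism of $F$ with $\sigma^2=1$ and $\chi(g^{-1})=\chi(g)^\sigma$ for all $g\in\gen X$, then this equation holds for all $g\in G$.
\item Some $s\in G$ invisible to $H$ moves a vector $u\in U_d$, where $d\in X$.
\end{enumerate}
Then $G$ is $\SL(V)$, or is $\SU(V)$, $\Sp(V)$ or $\Omega(V)$ for a suitable form.
\end{nummer}

\begin{proof}
Put $r=us-u$. By (a) the Galois conjugates of $\bar U$ are pairwise nonisomorphic. Hence $\Z H$ induces all of ${\rm End}_F(\bar U)$. For $\beta\in\Z H$, the action of $\alpha=(d-1)\beta(d-1)$ on $V$ depends only on that of $\beta$ on $\bar U$, and it can be any element of $W_d\otimes U_d$.

First suppose $\bar U^*$ is not a Galois conjugate of $\bar U$. Then the actions of $\beta$ and $\beta^*$ on $\bar U$ can be prescribed independently. So for each $\phi\in W_d$ there is an $\alpha$ acting on $V$ as $\phi\otimes u$, with $\alpha^*$ acting as $0$. Multiplying on the left by $\Z H$, we get the same for all $\phi$ in the $FH$-module $W$ generated by $W_d$. Now $t(\alpha,h)=1+(h^{-1}-1)\phi\otimes r$. Therefore $G$ contains $1+\psi\otimes r$ for all $\psi$ in the subspace $[H,W]$, which restricts onto $\bar U^*$. So $G$ is generated by full transvection groups, and one center has several axes. The latter is impossible in a symplectic group. By \R{mcl}, $G=\SL(V)$.

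Next suppose $\bar U^*\simeq\bar U^\sigma$. Then $\sigma^2=1$ by (a), and $V^*\simeq V^\sigma$ by (b) and \R{trace}. So $G$ preserves a nondegenerate Hermitian, alternating or symmetric form $f$. In characteristic $2$, irreducibility forces a symmetric form to be alternating. We have $r\in C_V(H)=U_H^\perp$. In particular $r\perp u$, and $f(us,us)=f(u,u)$ gives $f(r,r)=0$.

Let $M$ be the $FH$-module generated by $U_d$. It maps onto $\bar U$, so $[M,d]=U_d$ and $[M,H]=M$. Its radical is centralized by $d$, and so has trivial image in $\bar U$. Thus $M$ has rank at least $\dim\bar U$. As above, for each $w\in M$ some $\alpha$ acts as $v\mapsto f(v,w)u$. Then $\alpha^*$ acts as the adjoint $v\mapsto\varepsilon f(v,u)w$. With $w'=wh-w$, the element $t(\alpha,h)$ is
$$v\mapsto v+f(v,w')r-\varepsilon f(v,r)w'+\varepsilon f(w,w')f(v,r)r.$$
Unless $f$ is alternating in characteristic $2$, this is an $(r,-\varepsilon w')$-map, and \R{grow} applies with $Y=V$.

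In the remaining case let $Y$ be the quadratic space with $1$-dimensional radical and $Y/Y^\perp=V$. Compute $r=us-u$ and $w'=wh-w$ in $Y$, from any lifts of $u$ and $w$. Then $Q(r)=f(u,r)=0$ and $Q(w')=f(w,w')$. So the displayed formula defines an isometry of $Y$, which is the lift of $t(\alpha,h)$. The vectors $w'$ additively generate a subspace of $Y$ that maps onto $M$, and again \R{grow} applies.

By \R{eichler}(c), $G$ contains $\SU(Z)$, $\Sp(Z)$ or $\Omega(Z)$, where $Z$ is $Y$ or a complement to $Y^\perp$. As $G$ is perfect, equality holds.
\end{proof}

A chart is {\em classical} if, over $\bar F$, the group $\bar H$ is as in Theorem \ref{finite}(c). Its {\em field} $K_0$ is $\F_q$, or $\F_{q^2}$ in the unitary case. This field is generated by the traces of $\bar H$. For a captured set $X$, choose $K_0$-rational bases $(u_a)$ of $U_X$ and $(\phi_b)$ of $W_X$, with $\phi_a=f(\cdot,u_a)$ if $\bar H$ is defined by a form $f$. For $h\in H$ let $M(h)$ be the matrix $(\phi_b(u_ah))_{a,b}$.

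\begin{nummer}\label{witt}
Let $(H,\bar U)$ be a classical chart for $X$ whose dimension is large in terms of $\dim U_X$ and $\dim W_X$. Let matrices $M_{jl}$ over $K_0$ be given for $1\le j\ne l\le3$, with $M_{lj}=\varepsilon (M_{jl}^\sigma)^\top$ if there is a form. Then there are $x_1,x_2,x_3\in H$ with $M(x_jx_l^{-1})=M_{jl}$ such that the three spaces $U_Xx_j$ are independent, as are the three spaces $x_j^{-1}W_X$.

In particular, some $s$ invisible to $\gen X$ satisfies $U_Xs\cap U_X=0$ and $s^{-1}W_X\cap W_X=0$.
\end{nummer}

\begin{proof}
Work in the natural module over $K_0$. Give the direct sum of three copies of $U_X$ the form which is the given one on each copy and has the matrices $M_{jl}$ between the copies. This space embeds isometrically in the natural module. By Witt's theorem each copy is the image of $U_X$ under an isometry. Since $U_X^\perp$ is large, the isometry can be chosen in the quasisimple classical group. In the linear case do the same with the pairing between three copies of $U_X$ and three of $W_X$. For the last assertion take $M_{12}=M_{21}=M(1)$ and $s=x_1x_2^{-1}$.
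\end{proof}

\section{Limits of orbits and permutation groups}

In this section $V$ is infinite dimensional and $G$ is primitive. We say that $G$ has {\em permutation type} if it is isomorphic to a group of finitary permutations. Primitivity is used only through the first statement.

\begin{nummer}\label{normal}
A normal subgroup $N\ne1$ leaves no nonzero finite dimensional subspace invariant.
\end{nummer}

\begin{proof}
We have $C_V(N)=0$. So a minimal invariant subspace of finite dimension is a nontrivial irreducible $N$-module, and $V$ is the sum of its conjugates. The homogeneous components are finite dimensional because $N$ is finitary. They form a system of imprimitivity.
\end{proof}

\begin{nummer}\label{perm}
If $G$ has permutation type, then $G\simeq{\rm FAlt}(\Omega)$ or ${\rm FSym}(\Omega)$ with $\Omega$ infinite.
\end{nummer}

\begin{proof}
Nontrivial normal subgroups intersect nontrivially. Otherwise they commute, and one stabilizes $U_b$ for each $b$ in the other, contrary to \R{normal}. In a faithful finitary action choose $b\ne1$ whose support meets as few orbits as possible. The normal closure of $b$ is faithful on each of these orbits, and hence so is $G$.

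Among the faithful transitive finitary actions choose one in which $b$ has the smallest support. Suppose there is a nontrivial block system, and let $N$ be the kernel on the blocks. The blocks are finite, so each element of $N$ has finitely many $N$-conjugates. Their commutator spaces span an $N$-invariant subspace, so $N=1$ by \R{normal}. But $b$ moves fewer blocks than points. Thus the action is primitive, and \R{jordan} applies.
\end{proof}

\begin{nummer}\label{glue}
Suppose each finite $X\subseteq D$ is captured by a section which, after extension of scalars, is either a direct sum of subspaces of dimension at most $k$ permuted by $X$, or the heart of a permutation module for $\gen X$. Then $G$ has permutation type.
\end{nummer}

\begin{proof}
Let $\Omega_X$ be the set of summands or of points. An element of $X$ moves at most $2k+4$ of its members. Take an ultrafilter on the finite subsets of $D$ that contains the family of supersets of each such subset. Then $G$ acts finitarily on the ultraproduct of the $\Omega_X$.

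Suppose $b\neq1$ lies in the kernel $N$, and let $B\subseteq N$ be a finite set containing $b$. For some $X$, the set $B$ lies in $\gen X$ and is trivial on $\Omega_X$. Since $b$ is nontrivial on the section, the section is a direct sum whose summands are $B$-invariant. The element $b$ is nontrivial on at most $\deg b$ summands. So the $\gen B$-module generated by $U_b$ has dimension at most $k\deg b$. As $B$ is arbitrary, this contradicts \R{normal}.
\end{proof}

\begin{nummer}\label{zero}
If $F$ has characteristic $0$, $G$ is locally finite and $\chi(D^{k_1})$ is finite, then $G$ has permutation type.
\end{nummer}

\begin{proof}
By \R{trace}(b), $\chi(G)$ lies in a number field $K$. On the augmentation ideal of $\Z G$ put $(\alpha,\beta)={\rm Tr}_{K/\mathbb Q}\,\tr(\alpha\beta^*)$. Character theory of the finite subgroups shows that this form is integral, symmetric and positive semidefinite, and that its radical consists of the elements vanishing on $V$. It is invariant under right multiplication by $G$.

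Fix $1\ne d\in D$. Modulo the radical, let $\Lambda$ be the lattice spanned by the orbit $O=(d-1)G$, and let $\mathcal H$ be its real Hilbert completion. Inner products between elements of the weak closure $\bar O$ are integers, by separate weak continuity. So we can choose $0\ne z\in\bar O$ of minimal norm.

Let $\lambda\in\Lambda$, and suppose infinitely many distinct $z_j\in zG$ have $(z_j,\lambda)\ne0$. A subsequence converges weakly to some $z'\in\bar O$ with $|(z',\lambda)|\ge1$. Then $\|z'\|\ge\|z\|$, so the convergence is in norm. This contradicts $\|z_j-z_l\|\ge1$. Now $g\in G$ fixes every vector orthogonal to $\Lambda(g^{-1}-1)$, and this lattice has finite rank by \R{trace}(c). Hence $G$ is finitary on $zG$.

Suppose the kernel $N$ of this action is nontrivial. Then $[V,N]=V$, so $U_d\le U_L$ for a finite $L\le N$. Thus $\sum_{g\in L}(d-1)g$ vanishes on $V$, and $d-1$ is orthogonal to $C_{\mathcal H}(N)$. This subspace is $G$-invariant, so it is orthogonal to $\bar O$. As it contains $z$, we have a contradiction.
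\end{proof}

For the rest of the section, $F=\F_q$ and $G$ does not have permutation type. Put $\Phi=\sum_{d\in D}W_d$ and $\hat V=\Phi^*$. With the topology of pointwise convergence, $\hat V$ is a compact Hausdorff space containing $V$. The group $G$ acts on it by homeomorphisms: if $g-1=\sum\phi_j\otimes u_j$, then $zg=z+\sum z(\phi_j)u_j$. A {\em limit} of $y\in\hat V$ is an accumulation point of $yD^j$ for some $j$.

\begin{nummer}\label{limit}
Every nonzero $y\in\hat V$ has a nonzero limit.
\end{nummer}

\begin{proof}
Suppose $y$ has none. Then neither has any element of $yG$. Fix $0\ne u\in V$. By \R{length} there are $g_1,g_2,\ldots\in D^k$ with the $ug_n$ distinct. Fix a nonprincipal ultrafilter on the indices. Let $E$ be the set of ultralimits in $\hat V$ of sequences $v_n\in U_{g_n}$. As $|U_{g_n}|\le q^{k^2}$, the set $E$ is finite.

Let $\phi\in\Phi$. By \R{density} we can write $\phi\otimes u=\sum_{h\in X}\lambda_hh$ on $\hat V$, with $X\subseteq G$ finite. Let $z\in yG$ satisfy $z(\phi)\ne0$. Then
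$$z(\phi)\,ug_n=\sum_{h\in X}\lambda_h\,zhg_n.$$
So for some $h\in X$ the sequence $zhg_n$ is not constant on any set of the ultrafilter. Its ultralimit is then a limit of $zh$, and so equals $0$. Hence $zh=\lim(zh-zhg_n)\in E$, and $z$ lies in the finite set $EX^{-1}$.

Thus each $\phi\in\Phi$ is nonzero on only finitely many elements of $yG$, and $G$ acts finitarily on $yG$. The span of $yG$ contains a nonzero vector $yd-y$ of $V$, and therefore all of $V$. So the action is faithful, contrary to our assumption.
\end{proof}

\begin{nummer}\label{growth}
Let $0\ne u\in V$ and $r\ge1$. There is a $j$ such that, for every $m$, there are $m$-element subsets $Y_1,\dots,Y_r$ of $D^j$ for which the $m^r$ vectors $uy_1\cdots y_r$, $y_a\in Y_a$, are distinct.
\end{nummer}

\begin{proof}
By \R{limit} there are $j$ and nonzero $z_0=u,z_1,\dots,z_r$ such that $z_a$ is an accumulation point of $z_{a-1}D^j$. Put $O_r=\hat V$. Given a neighborhood $O_a$ of $z_a$, choose $Y_a\subseteq D^j$ of size $m$ such that the $z_{a-1}y$, $y\in Y_a$, are distinct interior points of $O_a$. Then choose a neighborhood $O_{a-1}$ of $z_{a-1}$ whose translates by $Y_a$ are disjoint subsets of $O_a$. In the end the sets $O_0y_1\cdots y_r$ are pairwise disjoint.
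\end{proof}

\begin{nummer}{\bf Theorem.}\label{invisible}
For each finite $X\subseteq G$ and $0\ne u\in V$, some element invisible to $\gen X$ moves $u$.
\end{nummer}

\begin{proof}
Choose bases $(u_a)$ of $U_X$ and $(\phi_b)$ of $W_X$. For $g\in G$ put
$$P(g)=\prod_{a,b}\ \prod_{e=\pm1}\Bigl(1-\bigl(\phi_b(u_ag^e)-\phi_b(u_a)\bigr)^{q-1}\Bigr).$$
Then $P(g)=1$ if $g$ is invisible to $\gen X$, and $P(g)=0$ otherwise. Put $c=2(q-1)\dim U_X\dim W_X$. Apply \R{growth} with $r=c+1$, and let $S$ be the set of the $m^{c+1}$ products $y_1\cdots y_r$. Let $L$ be generated by $X$ and the $Y_a$. Then $U_L$ and $W_L$ have dimension $O(m)$.

Fix $y\in S$. As a function of $x\in S$, the value $P(xy^{-1})$ is a polynomial of degree at most $c$ in the coordinates of the vectors $u_ax\in U_L$ and the functionals $x^{-1}\phi_b\in W_L$. So the matrix $(P(xy^{-1}))_{x,y\in S}$ has rank $O(m^c)$. For large $m$ it is therefore not the identity matrix. Hence $xy^{-1}$ is invisible for some $x\ne y$, and $ux\ne uy$.
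\end{proof}

\section{Finite groups}

In the first three statements $G$ is a finite irreducible group of dimension $n$ over an algebraically closed field, generated by a normal set $D$ of elements of degree at most $k$.

\begin{nummer}\label{socle}
If $G$ is primitive and $n>16k^2$, then $G$ has an irreducible quasisimple normal subgroup $S$ that lies in every nonscalar normal subgroup. It contains a nontrivial element of degree at most $2k$.
\end{nummer}

\begin{proof}
Let $N$ be a nonscalar normal subgroup. It is not centralized by $D$, so it contains an element $b\ne1$ of degree at most $2k$. By primitivity $V$ is homogeneous for $N$, so it has at most $2k$ irreducible summands. If there are several, some $d\in D$ moves one of them, which then has dimension at most $k$. As $n>2k^2$, the group $N$ is irreducible.

Let $S$ be a minimal nonscalar normal subgroup, and take $b\in S$. Some commutator of $b$ with $S$ is nontrivial, of degree at most $4k$, and thus nonscalar. So $S$ is perfect, and is a central product of conjugate quasisimple groups $S_1,\dots,S_t$. One of these contains a nontrivial commutator with $b$. If $t>1$, the tensor decomposition of $V$ gives this commutator degree at least $\sqrt n>4k$. Hence $t=1$. Finally, a normal subgroup not containing $S$ centralizes $S$, by the three subgroups lemma, and is scalar.
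\end{proof}

\begin{nummer}\label{lie}
Suppose $G$ is quasisimple and $G/Z(G)$ is of Lie type in the characteristic of the field. If $n$ is large in terms of $k$, then $G$ is as in Theorem \ref{finite}(c).
\end{nummer}

\begin{proof}
By \R{steinberg}, $V$ is a module for the algebraic group, of rank $l$ say. Put a nontrivial element of $D$ in a Borel subgroup. Either a commutator with the unipotent radical or its own unipotent part is a nontrivial unipotent element of degree at most $2k$. Write this element as a product $\prod x_\alpha(t_\alpha)$ over positive roots with $t_\alpha\neq0$. Choose such a root $\alpha$ on an extreme ray of the cone these roots span. Conjugating by a cocharacter that vanishes on $\alpha$ and is positive on the other roots, we obtain $x_\alpha(t_\alpha)$ as a limit. So this root element has degree at most $2k$.

Each $\alpha^\vee(t)$ is a product of at most four conjugates of it. Hence at most $8k$ weights, counted with multiplicity, are nonzero on $\alpha^\vee$. The Weyl conjugates of $\alpha^\vee$ span the cocharacter space, so there are at most $8kl$ nonzero weights. Moreover $V$ is the sum of its commutator spaces with the root subgroups of the simple roots and their negatives. So the zero weight space is spanned by one image of each weight space belonging to a nonzero multiple of a simple root. Therefore $n\le16kl$. Thus $l$ is large, $n<l^2/2$, and \R{steinberg} applies.
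\end{proof}

\begin{nummer}\label{normalizer}
Suppose $G$ has a normal subgroup which is $\Alt(m)$ on its heart, or one of the quasisimple groups in Theorem \ref{finite}(c). If $n$ is large in terms of $k$, then $G$ is as in (b) or (c) of that theorem.
\end{nummer}

\begin{proof}
Each $d\in D$ equals $\lambda d_0$, where $\lambda$ is a scalar and $d_0$ lies in $\Sym(m)$, respectively in $\GL_n(K_0)$ for the field $K_0$ of the classical group. The $\lambda^{-1}$-eigenspace of $d_0$ has codimension at most $k$. On a permutation module no eigenspace is larger than the fixed space, so $\lambda=1$ in the first case. In the second case $\lambda\in K_0$, since an eigenvalue of multiplicity greater than $n/2$ is fixed by the Galois group. If there is a form, $d$ is a similarity with a fixed space of dimension greater than $n/2$, hence an isometry.
\end{proof}

\begin{nummer}{\bf Theorem.}\label{quasisimple}
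Let a finite quasisimple irreducible group over an algebraically closed field contain a nontrivial element of degree at most $k$. If the dimension is large in terms of $k$, the group is as in (b) or (c) of Theorem \ref{finite}.
\end{nummer}

In characteristic $0$ we can reduce modulo a prime not dividing the group order. This preserves irreducibility, degrees and the character, and excludes (c). So it suffices to treat positive characteristic.

Suppose $(G_i,V_i)$ are counterexamples with dimensions $n_i\to\infty$. We realize $V_i$ over the finite field $K_i$ generated by the traces. Let $D_i$ consist of the conjugates of the given element and their inverses; for large $i$ it generates $G_i$. Fix a nonprincipal ultrafilter, to which ``almost all'' refers. Let $\mathbf G$, $\mathbf V$, $K$ and $D$ be the ultraproducts. Put $G=\gen D$, a normal subgroup of $\mathbf G$, and $V=[\mathbf V,G]$.

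By \R{density} and \L o\'s's theorem, the span of $G$ contains $W_d\otimes U_e$ for all $d,e\in D$. Also, the spaces $W_d$ separate the vectors of $\mathbf V$, and none of their nonzero elements vanishes on $V$. So $G$ acts faithfully and absolutely irreducibly on the infinite dimensional space $V$, with the same degrees and traces as on $\mathbf V$. Section 3 therefore applies to $G$.

\begin{nummer}\label{notperm}
$G$ is primitive and does not have permutation type.
\end{nummer}

\begin{proof}
For almost all $i$, the group $G_i/Z(G_i)$ is not alternating. Indeed, $G_i$ is generated by at most $\log_2|G_i|$ elements of $D_i$. If the quotient were $\Alt(m)$, then $m$ would be large and $n_i\le k\log_2(m!)<m^2/5$. By \R{james} we would not have a counterexample.

Suppose $V$ is imprimitive. The blocks have dimension at most $k$, and each $d\in D$ moves at most $2k$ of them. Let $B$ be a block. By \R{length}, applied to the permutation module, the set of all blocks is $BD^{2k}$. Now $B$ is an ultraproduct of subspaces $B_i$. So for almost all $i$ the set $B_iD_i^{2k}$ is a nontrivial orbit of $G_i$, on which each element of $D_i$ moves at most $2k$ points. Pass to a primitive quotient of this action. Its kernel is central, so its degree tends to infinity. Then \R{jordan} makes $G_i/Z(G_i)$ alternating, a contradiction.

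Suppose $G$ has permutation type. By \R{perm} it is ${\rm FAlt}(\Omega)$ or ${\rm FSym}(\Omega)$. Its automorphisms are induced by $\Sym(\Omega)$, see \cite[\S8.2]{dm}. So the set $T$ of $3$-cycles is a conjugacy class of $\mathbf G$, and is thus an ultraproduct of classes $T_i$.

Fix distinct points $a,b,c_1,c_2,c_3$ and put $t_j=(a\,b\,c_j)$. Let $\Sigma$ be the set of $t\in T$ such that, for each $j$, either $t=t_j$ or $tt_j$ has order $2$. Then $\Sigma$ consists of all the cycles $(a\,b\,c)$. By its definition it is an ultraproduct of sets $\Sigma_i$. Every element of $T$ is a word of bounded length in $\Sigma$. Hence, for almost all $i$, the set $\Sigma_i$ generates $G_i$ and satisfies $t^3=(tt')^2=1$ for distinct $t,t'\in\Sigma_i$. This is Carmichael's presentation of $\Alt(|\Sigma_i|+2)$, again a contradiction.
\end{proof}

A finite $X\subseteq D$ is represented by sets $X_i\subseteq D_i$. By \R{charts} these have charts $(H_i,\bar U_i)$ of bounded dimension, with boundedly many generators. We call them the charts of $X$. Their generators form a finite subset of $D$, and the ultraproduct of the $\bar U_i$ is a section of $V$ capturing $X$. By enlarging $X$ we can make the dimension as large as we like.

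\begin{nummer}\label{twoconditions}
\begin{enumerate}
\item There is a finite $X\subseteq D$ such that $\chi(\gen{X_i})$ generates $K_i$ for almost all $i$.
\item Let $Y\subseteq D$ be finite and $0\neq u\in U_Y$. For almost all $i$, some element of $G_i$ invisible to $\gen{Y_i}$ moves $u_i$.
\end{enumerate}
\end{nummer}

\begin{proof}
First suppose $G$ is locally finite. Then the orders of the elements of $D_i^{k_1}$ are bounded on a set of the ultrafilter, as otherwise $D^{k_1}$ contains an element of infinite order. So $\chi(D^{k_1})$ is a finite set of sums of roots of unity. By \R{zero} and \R{notperm}, $K$ has positive characteristic. By \R{trace}(b) the field $K_i$ is generated by $\chi(D_i^{k_1})$. Hence $K$ is finite and (a) holds. Theorem \ref{invisible} gives (b).

Now suppose that a finite $X_0\subseteq D$ generates an infinite group. We claim that the charts of every large enough $X\supseteq X_0$ are classical for almost all $i$. By \R{glue} and \R{notperm}, they are primitive over $\bar K_i$. The groups $\gen{(X_0)_i}$ have unbounded order and are faithful on $\bar U_i$. They contain no nontrivial scalars once $\dim\bar U_i>\dim U_{X_0}$. So the subgroup $\Gamma_1$ of $\bar H_i$ given by \R{lp} is nonscalar, and contains the group $S$ of \R{socle}. The solvable group $\Gamma_2$ is scalar. Thus $S/Z(S)$ is of Lie type in the characteristic of $K_i$. The claim follows from \R{lie} and \R{normalizer}. Now \R{witt}, applied in a large chart capturing $Y$, gives (b).

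For (a) consider the set
$$\Theta=\{\tr\bigl((d_1-1)(d_2-1)(d_3-1)\bigr)\mid d_1,d_2,d_3\in D\},$$
which is the ultraproduct of the analogous sets $\Theta_i$. Take a large classical chart of $G_i$ with field $K_0$, capturing some $d\ne1$ of $D_i$. Write $d-1=\sum A_{ba}\phi_b\otimes u_a$ in rational bases, so that $A$ is invertible over $K_0$. For $d_j=d^{x_j}$ with $x_j$ as in \R{witt}, the trace above equals $\tr(AM_{12}AM_{23}AM_{31})$. It therefore takes every value in $K_0$.

Any finitely many elements of $\chi(G)$ lie in the ultraproduct of such fields $K_0$, and so in a subfield contained in $\Theta$. Each element of $\Theta$ is an integral combination of elements of $\chi(G)$. Hence $\Theta$ is a field containing $\chi(G)$. For almost all $i$, then, $\Theta_i$ is a field containing $\chi(D_i^{k_1})$, and $\Theta_i=K_i$ by \R{trace}(b). So three elements of $D_i$ yield a generator of $K_i$, which proves (a).
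\end{proof}

\noindent{\em Proof of Theorem \ref{quasisimple}. }
Take $X$ as in \R{twoconditions}(a). The field $K_i$ has at most two automorphisms $\sigma$ with $\sigma^2=1$. By \R{trace}(a), if $\chi(g^{-1})=\chi(g)^\sigma$ fails on $G_i$, it fails on $D_i^{k_1}$. So, after enlarging $X$, conditions (a) and (b) of Theorem \ref{recognition} hold for almost all $i$, and the charts of $X$ have dimension greater than $2k^2+2k$. Condition (c) follows from \R{twoconditions}(b), applied to the generators of these charts. Thus almost all $G_i$ are classical, a contradiction.\hfill$\Box$\medskip

\noindent{\em Proof of Theorem \ref{finite}. }
If $G$ is imprimitive, choose a block system on which $G$ acts primitively. The blocks have dimension at most $k$, so there are at least $n/k$ of them. Each generator moves at most $2k$ blocks, and \R{jordan} gives (a). If $G$ is primitive, apply Theorem \ref{quasisimple} with $2k$ to the subgroup $S$ of \R{socle}, and then apply \R{normalizer}.\hfill$\Box$

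\section{Groups of infinite dimension}

Let $G$ be as in Theorem \ref{infinite}. An endomorphism commuting with $G$ has an eigenvector in some $U_d$, so $G$ is absolutely irreducible. Moreover $G$ is locally finite. Indeed, under the alternative hypothesis $\chi(G)\subseteq\bar\F_p$ by \R{trace}(b). By \R{trace}(c), each finitely generated subgroup then lies in a finite dimensional $\bar\F_p$-algebra, and so is finite.

We enlarge $D$ to the set of all elements of degree at most $k$. In view of \R{perm}, we assume that $G$ does not have permutation type. By \R{glue} and Theorem \ref{finite}, there is a finite $X_0\subseteq D$ all of whose charts are classical and of large dimension. Call a finite subgroup $H$ generated by elements of $D$ {\em tight} if the maps $h-1$, $h\in H$, span $W_H\otimes U_H$.

\begin{nummer}\label{split}
Every finite $X$ with $X_0\subseteq X\subseteq D$ lies in a tight subgroup $L$ with $V=U_L\oplus C_V(L)$.
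\end{nummer}

\begin{proof}
Let $(H,\bar U)$ be a chart for $X$, and let $H_1$ be the normal closure of $X$ in $H$. On $\bar U$ it induces a group containing the quasisimple classical group. The section captures each $H$-conjugate of an element of $X$. So for two such conjugates $d,e$ we have $(d-1)FH_1(e-1)=W_d\otimes U_e$. Hence $H_1$ is tight.

We next arrange that $\dim U_{H_1}=\dim W_{H_1}$. This is automatic if every finite subset of $D$ has a chart defined by a form. Otherwise we can enlarge $X$ so that all its charts are of linear type. Then $\bar U$ is not a Galois conjugate of its dual as an $H_1$-module. As in the proof of Theorem \ref{recognition}, some $\alpha$ in the augmentation ideal of $\Z H_1$ acts as a nonzero $\phi\otimes u\in W_d\otimes U_d$, with $d\in X$, while $\alpha^*$ acts as $0$. Choose $h\in H_1$ such that $\psi=(h^{-1}-1)\phi$ does not vanish on $U_{H_1}$. Choose $s$ invisible to $H_1$ as in \R{witt}. Then
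$$t(\alpha,h)=1+\psi\otimes(us-u),\qquad us-u\notin U_{H_1}.$$
Adjoining this transvection preserves tightness and $W_{H_1}$, and raises $\dim U_{H_1}$ by one. Dually, with $\alpha^*$ in place of $\alpha$, we can raise $\dim W_{H_1}$ alone. Repeating this makes the dimensions equal.

Now take a large classical chart for $H_1$. Choose the bases so that $M(1)={\rm diag}(C,0)$ with $C$ invertible. If the zero block is absent, take $L=H_1$. If not, apply \R{witt} with $M_{12}={\rm diag}(0,I)$ and $M_{21}=\pm M_{12}$, and put $L=\gen{H_1,H_1^{x_2x_1^{-1}}}$. The pairing between $U_L$ and $W_L$ has matrix
$$\begin{pmatrix}M(1)&M_{12}\\ M_{21}&M(1)\end{pmatrix},$$
which is invertible. So $V=U_L\oplus C_V(L)$. Both off-diagonal blocks are nonzero, so products of the spans of the two tight groups yield all of $W_L\otimes U_L$.
\end{proof}

\noindent{\em Proof of Theorem \ref{infinite}. }
The groups $L$ of \R{split} form a directed family with union $G$. Each $(L,U_L)$ is a chart for $X_0$. So the last term $S_L$ of the derived series of $L$ is a quasisimple classical group on $U_L$, over the field $K_L$ of the chart. The $S_L$ and the $K_L$ increase with $L$. Their unions are a normal subgroup $S$ of $G$ and a locally finite field $K$.

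Pass to a cofinal family in which all $L$ contain a fixed $L_0$ and have the same type: linear, unitary, symplectic or orthogonal. Let $u$ span the image of an element of $\Z L_0$ of rank one on $V$. Then $V_L=u\,\Z L$ is a $K_L$-form of $U_L$, and is a natural module for $S_L$. The union $V_0$ of the $V_L$ is a $G$-invariant $K$-form of $V$.

In the linear case let $\Phi\le V_0^*$ be the union of the duals of the $V_L$, extended by zero on $C_V(L)$. In the other cases the invariant form on $V_L$ is unique up to a scalar. The field involutions are compatible, since each maps $\chi(g)$ to $\chi(g^{-1})$. So, once normalized on $V_{L_0}$, the forms extend each other. They define a nondegenerate form on $V_0$.

Each defining generator of the corresponding finitary group of Section 2 is defined over some $V_L$ and trivial on $C_V(L)$, and so lies in $S_L$. Conversely, each $S_L$ is generated by such elements. Hence $S$ is that finitary group.\hfill$\Box$\medskip

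\noindent{\em Proof of Corollary \ref{hallthm}. }
Let $G$ be locally finite, simple and finitary, but not linear of finite degree. We may take the field to be algebraically closed. As $G$ is not locally nilpotent, it has an element $d\ne1$ of order not divisible by the characteristic. Let $v$ be an eigenvector of $d$ that is not fixed. The module generated by $v$, modulo a maximal submodule, is irreducible and nontrivial. It is therefore faithful, finitary and infinite dimensional.

The conjugates of $d^{\pm1}$ generate $G$. Since $G$ is simple, \R{normal} holds, and this was the only use of primitivity in the proof of Theorem \ref{infinite}. So the conclusion of that theorem holds. By simplicity, $G$ is ${\rm FAlt}(\Omega)$ or equals the normal subgroup in (b).\hfill$\Box$

\end{document}
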